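\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\rd}{\,{\rm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A contact angle criterion for the Muskat problem]{The Muskat problem without surface tension: a sharp contact angle criterion and the instability of the Dietz tongue}
\author{Claude}
\date{Autonomous unpublished manuscript}

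\begin{abstract}
We consider the two-phase Muskat problem without surface tension in a smooth container in $\R^d$, $d\geq2$. The interface meets the impermeable wall transversally, along a contact line that is free to move. We show that the Rayleigh--Taylor condition must then be supplemented by a second condition: at every contact point, the more viscous fluid has to fill the acute angle. Under both conditions the problem generates a semiflow on interfaces of little H\"older class $h^{1+\alpha}$, the contact line becomes smooth instantly, and horizontal equilibria are exponentially stable. If the angle condition fails on a non-vertical wall, arbitrarily small perturbations produce data without a classical solution. Finally, Dietz's tilted planar front in an inclined channel is unstable whenever the viscosities differ: it has arbitrarily small smooth perturbations from which no weak solution stays Lipschitz close to it for any positive time.
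\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

This paper deals with two immiscible, incompressible fluids that saturate a homogeneous porous body $\Omega\subset\R^d$, $d\geq 2$, with a smooth impermeable boundary. Except in Theorem~\ref{MT3} and Section~\ref{S:5}, $\Omega$ is a bounded domain. By an \emph{interface} we mean a compact connected hypersurface $\Gamma\subset\ov\Omega$ that divides $\Omega$ into two domains $\Omega^\pm$ and meets $\p\Omega$ transversally along its boundary $\p\Gamma=\Gamma\cap\p\Omega\neq\emptyset$, the \emph{contact line}. Let $\nu$ be the unit normal of $\Gamma$ directed into $\Omega^+$, let $n$ be the outer unit normal of $\p\Omega$, and write $[w]:=w^+-w^-$.

The fluids have viscosities $\mu^\pm>0$, densities $\rho^+\neq\rho^-$, velocities $v^\pm$, and pressures $p^\pm$. We normalize the permeability to one, denote gravity by $\mathsf g>0$, and put
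\[
u^\pm(z):=p^\pm(z)+\mathsf g\rho^\pm z_d,\qquad \gamma(z):=\mathsf g[\rho]z_d .
\]
Without surface tension, the Muskat problem \cite{Mu34} reads
\begin{equation}\label{M}
\left.
\begin{aligned}
\mu^\pm v^\pm+\nabla u^\pm=0,\quad \dv v^\pm&=0&&\text{in }\Omega^\pm(t),\\
v^\pm\cdot n&=0&&\text{on }\p\Omega^\pm(t)\cap\p\Omega,\\
[u]=\gamma,\quad [v]\cdot\nu&=0&&\text{on }\Gamma(t),\\
V&=v^\pm\cdot\nu&&\text{on }\Gamma(t),
\end{aligned}
\right\}
\end{equation}
where $V$ is the normal velocity of $\Gamma(t)$ and $\Gamma(0)$ is given. Neither the position of the contact line nor the contact angle is prescribed.

For a given ${\rm C}^1$ interface, the first three lines of \eqref{M} form the \emph{fixed-time problem}. It has a solution $u^\pm\in H^1(\Omega^\pm)$, unique up to a common constant. We call this solution \emph{classical} if $u^\pm\in{\rm C}^1(\ov{\Omega^\pm})$. In that case $[\nabla p]=a\nu$ for a continuous function $a$, and the Rayleigh--Taylor condition \cite{ST58} is
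\begin{equation}\label{RT}
a=[\nabla p]\cdot\nu>0\qquad\text{on }\Gamma .
\end{equation}

We show that well-posedness is governed by \eqref{RT} together with the \emph{angle condition}
\begin{equation}\label{AC}
[\mu]\,\nu\cdot n>0\qquad\text{on }\p\Gamma .
\end{equation}
If $\theta^\pm$ are the opening angles of $\Omega^\pm$ at a contact point, then $\theta^++\theta^-=\pi$ and $\cos\theta^+=\nu\cdot n$. Thus \eqref{AC} says that the viscosities differ and that the more viscous fluid fills an acute angle.

For classical solutions the contact angle determines the speed of the contact line. Indeed, multiplying $a\nu=-[\mu v]-\nabla\gamma$ by $n$ and by $\nu$ gives
\begin{equation}\label{CL}
a\,\nu\cdot n=-\nabla\gamma\cdot n,\qquad
[\mu](\nu\cdot n)V=\nabla\gamma\cdot\big(n-(\nu\cdot n)\nu\big)\qquad\text{on }\p\Gamma .
\end{equation}
Under \eqref{AC}, the contact line therefore moves wherever the conormal of $\Gamma$ is not horizontal.

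\subsection*{Overview of known results}
For interfaces that stay away from the wall, local well-posedness under \eqref{RT} is well understood; see \cite{Yi96,Am04,CCG11,EM11} for the planar problem. In every dimension and all subcritical Sobolev spaces it is due to Nguyen and Pausader \cite{NP20} and, as a semiflow of classical solutions, to Matioc and Prokert \cite{MP26}.

Much less is known when the interface reaches the wall. For equal viscosities, Zlato\v s \cite{Zl24} treats smooth planar graphs that touch a flat bottom, necessarily tangentially. Vasylyeva \cite{Va24} proves local solvability for a planar two-phase problem with contact angles below $\pi/4$. There the pressure is prescribed on the wall and the contact points do not move. Moving contact points have been studied for one fluid with surface tension. Kn\"upfer and Masmoudi \cite{KM15} prove well-posedness for a small prescribed angle, and Bocchi, Castro, and Gancedo \cite{BCG25} obtain global a priori estimates near equilibria. We know of no published existence theorem for \eqref{M} on an open set of transversal interfaces, even in the plane and near an equilibrium.

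The best known explicit solution with moving contact points is due to Dietz \cite{Di53}. It is a tilted straight front travelling along an inclined channel. In reservoir engineering this \emph{Dietz tongue} is regarded as stable below a critical flow rate \cite[Chapter 10]{Da78}, and the rate condition is precisely \eqref{RT}. A straight front, however, violates \eqref{AC} at one of the two walls.

\subsection*{Plan of the paper and main results}
The role of \eqref{AC} comes from a classical corner exponent for transmission problems \cite{Ke71}. At a contact point, let $\lambda$ be the solution of
\begin{equation}\label{lam}
\mu^+\cot(\lambda\theta^+)+\mu^-\cot(\lambda\theta^-)=0,\qquad 0<\lambda<\frac{\pi}{\max\{\theta^+,\theta^-\}} .
\end{equation}
On this interval the left side decreases strictly from $+\infty$ to $-\infty$, and its value at $1$ is $[\mu]\cot\theta^+$. Hence $\lambda\in(0,2)$ depends continuously on $\theta^+$, and $\lambda-1$ has the sign of $[\mu]\,\nu\cdot n$.

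We parametrize interfaces in a \emph{collar}. This is a smooth interface $\Sigma$ together with smooth coordinates $(x,s)\in\Sigma\times[-4\delta,4\delta]$ on a neighborhood of $\Sigma=\{s=0\}$ in $\ov\Omega$, such that $s>0$ on the plus side and the volume element is ${\rm d}\Sigma\rd s$. For $f\in{\rm C}^1(\Sigma)$ with $|f|<\delta$, let $\Gamma_f:=\{s=f(x)\}$. Every ${\rm C}^1$ interface has this form in some collar. To see this, choose a smooth vector field that is transversal to it and tangent to $\p\Omega$, follow its flow from a ${\rm C}^1$-close smooth interface, and parametrize the flow lines by swept volume.

For $\alpha\in(0,1)$, and with $h^r$ denoting the little H\"older spaces, set
\[
\cV_\alpha:=\{f\in h^{1+\alpha}(\Sigma):\ |f|<\delta,\ \lambda>1+\alpha\text{ on }\p\Gamma_f\}.
\]
Any interface $\Gamma_f$ that has a H\"older continuous normal and satisfies \eqref{AC} has $f\in\cV_\alpha$ for all small $\alpha$. In Section~\ref{S:2} we prove that the fixed-time solution is classical for $f\in\cV_\alpha$, and that
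\[
\cO_\alpha:=\{f\in\cV_\alpha:\ \Gamma_f\text{ satisfies \eqref{RT}}\}
\]
is open in $h^{1+\alpha}(\Sigma)$.

In Section~\ref{S:3} we show that \eqref{M} is parabolic on $\cO_\alpha$, although $f$ satisfies no boundary condition on $\p\Sigma$. As in \cite{MP26}, we connect the linearization to a simpler operator, prove a resolvent estimate along the path by localization, and apply the theory of \cite{Lu95}. At the contact line the localized operators are not Fourier multipliers. We treat them by Simon's scaling method \cite{Si97} and a Liouville theorem in a wedge, proved in Appendix~\ref{S:A}. The outcome is our first result.

\begin{thm}\label{MT1}
Let $\alpha\in(0,1)$ and $f_0\in\cO_\alpha$.
\begin{itemize}
\item[(i)] {\bf (Well-posedness)} Problem \eqref{M} with $\Gamma(0)=\Gamma_{f_0}$ has a unique maximal solution $\Gamma(t)=\Gamma_{f(t)}$ with
\[
f\in{\rm C}([0,T^+),\cO_\alpha)\cap{\rm C}^1([0,T^+),h^\alpha(\Sigma)),\qquad u^\pm(t)\in{\rm C}^{1+\alpha}(\ov{\Omega^\pm(t)}),
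\]
the potentials being unique up to a common function of time. These solutions form a semiflow on $\cO_\alpha$.
\item[(ii)] {\bf (Smoothing)} The restrictions of $f$ to $(0,T^+)\times(\Sigma\setminus\p\Sigma)$ and to $(0,T^+)\times\p\Sigma$ are smooth.
\item[(iii)] {\bf (Stability)} Assume that $\Sigma$ is horizontal with $\nu=e_d$, that $\rho^->\rho^+$, and that $0\in\cV_\alpha$. There are $\e,c,C>0$ such that $\|f_0\|_{1+\alpha}\leq\e$ and $\int_\Sigma f_0=0$ imply $T^+=\infty$ and $\|f(t)\|_{1+\alpha}\leq Ce^{-ct}\|f_0\|_{1+\alpha}$.
\end{itemize}
\end{thm}

In a ball, for example, (iii) applies to every level below the center if the heavier fluid is more viscous, and to every level above the center if the lighter fluid is more viscous.

Section~\ref{S:4} shows that the angle condition cannot be weakened.

\begin{thm}\label{MT2}
Let $f_0\in h^{1+\alpha}(\Sigma)$ with $|f_0|<\delta$. Assume that $[\mu]\,\nu\cdot n\leq0$ at a point of $\p\Gamma_{f_0}$ where the wall is not vertical. Then $f_0$ is the limit in $h^{1+\alpha}(\Sigma)$ of smooth functions $f$ for which the fixed-time problem has no classical solution.
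\end{thm}

Where the wall is vertical, \eqref{CL} shows that \eqref{RT} forces a right contact angle, which an arbitrarily small tilt destroys. So, for any wall, \eqref{AC} holds as soon as all smooth interfaces near $\Gamma_{f_0}$ have classical fixed-time solutions satisfying \eqref{RT}. For equal viscosities this never happens.

Theorem~\ref{MT2} leaves room for solutions with singular velocities. In Section~\ref{S:5} we exclude these too near the Dietz tongue. Let $\Omega=\R\times(0,1)$, with coordinates $z=(x,y)$ and a constant gravity vector $\mathbf g$, and let both fluids have velocity $Qe_1$ at infinity. In the frame moving with this velocity, the potentials $u^\pm=p^\pm-\rho^\pm\mathbf g\cdot z+\mu^\pm Qx$ solve \eqref{M} with $v\in L_2(\Omega)$ and
\[
\gamma=\gamma_1x+\gamma_2y,\qquad(\gamma_1,\gamma_2):=[\mu]Qe_1-[\rho]\mathbf g .
\]
We take $\Omega^\pm(t)=\{x\gtrless f(t,y)\}$. If $\gamma_1\gamma_2\neq0$, the Dietz tongue is the equilibrium $f=s_*y$ with $s_*:=-\gamma_2/\gamma_1$. It satisfies \eqref{RT} exactly when $\gamma_1<0$. After a reflection in $y$ we may assume $s_*>0$. Weak solutions are defined in \eqref{psi}--\eqref{kin} below.

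\begin{thm}\label{MT3}
Let $\mu^+\neq\mu^-$. Let $f_0$ be a Lipschitz function on $[0,1]$ such that $\gamma_1f_0'+\gamma_2$ does not change sign and does not vanish almost everywhere. Then there are no $T>0$ and $M\geq1$ for which \eqref{M} has a weak solution on $[0,T]$ with $f(0)=f_0$ and
\begin{equation}\label{slope}
M^{-1}\leq\p_yf(t,\cdot)\leq M\quad\text{a.e.},\qquad 0\leq t\leq T.
\end{equation}
\end{thm}

The theorem applies to $f_0=s_*y+\e k(y)$ for every $\e\neq0$ and every smooth, monotone, nonconstant $k$. One may take $k$ of mean zero and constant near both walls. Thus the Dietz tongue is unstable in the Lipschitz norm at all flow rates, including those below the critical one. We make no claim about weaker norms, or about solutions that overturn or become tangent to the wall.

\subsection*{Notation and tools}
We write $\|\cdot\|_r$ for the norm of ${\rm C}^r$, and $h^r$ for the closure of the smooth functions in ${\rm C}^r$. The two sides of $\Sigma$ are $D^\pm$. The spaces ${\rm C}^r_\pm$, $h^r_\pm$, and $H^1_\pm$ consist of pairs of functions on $\ov{D^+}$ and $\ov{D^-}$, and gradients are taken on each side. The piecewise constant function $\sigma$ has the values $\sigma^\pm:=1/\mu^\pm$. Spaces are complexified in spectral arguments.

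Let $E_1\hookrightarrow E_0$ be densely embedded Banach spaces, $\cO\subset E_1$ open, and $\Phi\in{\rm C}^\infty(\cO,E_0)$. Assume that each derivative $\p\Phi(f)$, with domain $E_1$, generates an analytic semigroup on $E_0$. We use the following facts about $f'=\Phi(f)$.
\begin{itemize}
\item[(L1)] Each $f_0\in\cO$ has a maximal solution in ${\rm C}([0,T^+),\cO)\cap{\rm C}^1([0,T^+),E_0)$, and these solutions form a semiflow. Any solution in this class that is H\"older continuous in time with values in $E_1$ agrees with it \cite[Theorem 8.1.1 and Section 8.2]{Lu95}.
\item[(L2)] If $\Phi$ also depends smoothly on finitely many parameters, the solution is a smooth $E_1$-valued function of $t>0$ and of the parameters \cite[Corollary 8.3.8]{Lu95}.
\item[(L3)] If $\Phi(0)=0$ and $\p\Phi(0)$ has negative spectral bound, then $0$ is exponentially stable in $E_1$ \cite[Theorem 9.1.2]{Lu95}.
\end{itemize}

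We also use the Schauder estimate across a hyperplane. If $A$ is uniformly elliptic and $A$, $F$ are of class ${\rm C}^\alpha$ on each side, then weak solutions of $\dv(A\nabla W+F)=0$ are locally of class ${\rm C}^{1+\alpha}$ up to the hyperplane on each side, with $\|\nabla W\|_\alpha$ controlled by $\|\nabla W\|_{L_2}+\|F\|_\alpha$; see \cite{Do12}. By even reflection this covers conormal boundary conditions.

\section{H\"older regularity for the fixed-time problem}\label{S:2}

Here we show that for $f\in\cV_\alpha$ the velocity is H\"older continuous up to the contact line and depends smoothly on $f$.

Near $\Sigma$ we use coordinates $(x,s)$ with $x$ in a chart of $\Sigma$. In a boundary chart, the wall is $\{x_1=0\}$ and $\Omega$ lies in $\{x_1>0\}$. Coefficient matrices and fluxes are transformed as densities, so weak formulations keep their form. The wedge $\K$, its interface $S$, its edge variable $y$, and its half-balls $B_R$ are introduced in Appendix~\ref{S:A}.

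\begin{prop}\label{P:S}
Let $A\in{\rm C}^\alpha(\ov\Omega)$ be symmetric and positive definite. Assume that $\lambda>1+\alpha$ on $\p\Sigma$, the angles being measured in the metric $A^{-1}$. Let $F\in{\rm C}^\alpha_\pm$ be a vector field.
\begin{itemize}
\item[(i)] For $g\in{\rm C}^{1+\alpha}(\Sigma)$, the mean-free solution $W\in H^1_\pm$ of
\begin{equation}\label{TP}
[W]=g,\qquad\int_\Omega(\sigma A\nabla W+F)\cdot\nabla\varphi=0\quad\text{for all }\varphi\in H^1(\Omega)
\end{equation}
belongs to ${\rm C}^{1+\alpha}_\pm$, and $\|W\|_{1+\alpha}\leq C(\|F\|_\alpha+\|g\|_{1+\alpha})$.
\item[(ii)] For mean-free $q\in{\rm C}^\alpha(\Sigma)$, the mean-free solutions $W^\pm\in H^1(D^\pm)$ of
\[
\int_{D^\pm}(\sigma A\nabla W+F)\cdot\nabla\varphi=\pm\int_\Sigma q\varphi\quad\text{for all }\varphi\in H^1(D^\pm)
\]
satisfy $\|W\|_{1+\alpha}\leq C(\|F\|_\alpha+\|q\|_\alpha)$.
\item[(iii)] Both solution operators depend smoothly on $A$. If $A$ and the data are of little H\"older class, then $W\in h^{1+\alpha}_\pm$.
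\end{itemize}
\end{prop}

\begin{proof}
(i) Put $M:=\|F\|_\alpha+\|g\|_{1+\alpha}$. The Lax--Milgram lemma gives $\|W\|_{H^1_\pm}\leq CM$. We use Campanato's iteration \cite{Ca65} at the contact line.

\smallskip
\noindent{\bf Step 1.} Fix $z_0\in\p\Sigma$. After an affine change of the chart coordinates and division of the equation by a constant, we have $z_0=0$ and $A(0)=I$, and the phases coincide with $\K^\pm$ in $B_{R_0}$. By compactness, $R_0$ and all constants below can be chosen independent of $z_0$. Write $|G|_R^2:=R^{-d}\int_{B_R}|G|^2$.

Let $g_1$ be the first order Taylor polynomial of $g$ at $0$. Let $\mathcal P$ be the set of piecewise affine $P$ with $[P]=g_1$ such that $\sigma\nabla P+F(0)$ is tangent to the wall and has a continuous normal component across $S$. By Lemma~\ref{L:A1}, $\mathcal P$ has an element with $|\nabla P|\leq CM$. It is also invariant under adding linear functions of $y$. Let $P_R\in\mathcal P$ attain
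\[
X(R):=\min_{P\in\mathcal P}|\nabla(W-P)|_R .
\]

Extend $g-g_1$ constantly in $s$ to the plus side and by zero to the minus side. This gives a function $G$ with $|\nabla G|\leq CMR^\alpha$ in $B_R$. Let $e$ be such that $e-G\in H^1(B_R)$ vanishes on the spherical part of the boundary and
\[
\int_{B_R}\big(\sigma\nabla e+\sigma(A-I)\nabla W+F-F(0)\big)\cdot\nabla\varphi=0
\]
for all $\varphi\in H^1(B_R)$ vanishing there. Then $|\nabla e|_R\leq CR^\alpha(M+|\nabla W|_R)$, and $W-P_R-e$ is $\sigma$-harmonic in $B_R$. Lemma~\ref{L:A2} yields, for $\vartheta\in(0,1)$,
\begin{equation}\label{camp}
X(\vartheta R)\leq C\vartheta^{\lambda-1}X(R)+C_\vartheta R^\alpha(M+|\nabla W|_R).
\end{equation}

Fix $\vartheta$ with $C\vartheta^{\lambda-1}\leq\vartheta^\alpha/2$, and set
\[
R_j:=\vartheta^jR_0,\qquad X_j:=R_j^{-\alpha}X(R_j),\qquad Y_j:=M+\sum_{i\leq j}X(R_i).
\]
We have $X_0+|\nabla P_{R_0}|\leq CM$ and $|\nabla P_{R_{j+1}}-\nabla P_{R_j}|\leq CX(R_j)$. Hence $|\nabla W|_{R_j}\leq CY_j$, and \eqref{camp} becomes $X_{j+1}\leq X_j/2+CY_j$. By induction $X_{j+1}\leq CY_j$, so that $Y_{j+1}\leq(1+CR_{j+1}^\alpha)Y_j$. Thus $Y_j+X_j\leq CM$ for all $j$. The gradients $\nabla P_{R_j}$ therefore converge to the gradient of some $P^{z_0}\in\mathcal P$ with
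\begin{equation}\label{edge}
|\nabla P^{z_0}|\leq CM,\qquad|\nabla(W-P^{z_0})|_R\leq CMR^\alpha\quad\text{for }R\leq R_0 .
\end{equation}

\smallskip
\noindent{\bf Step 2.} Return to a fixed boundary chart. Applying \eqref{edge} on overlapping balls gives
\[
|\nabla P^{z_0}-\nabla P^{z_1}|\leq CM|z_0-z_1|^\alpha,\qquad z_0,z_1\in\p\Sigma.
\]
Let $z$ have a small distance $r$ from $\p\Sigma$, attained at $z_0$. The ball of radius $r/2$ about $z$ meets at most one of $\Sigma$ and $\p\Omega$. In this ball, $W-P^{z_0}-G$ has no jump and solves the equation in \eqref{TP} with a new $F$, of size $CMr^\alpha$ and with H\"older seminorm at most $CM$. By \eqref{edge} and the rescaled Schauder estimate across a hyperplane,
\[
|\nabla W-\nabla P^{z_0}|\leq CMr^\alpha
\]
on the ball of radius $r/4$, and the H\"older seminorm of $\nabla W$ on each side is at most $CM$ there.

For two points of one phase whose distance is less than a quarter of the larger of their distances to $\p\Sigma$, use the seminorm bound. For all other pairs, use the two displayed bounds. This proves the estimate near $\p\Sigma$. Elsewhere it is the usual Schauder estimate.

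\smallskip
(ii) In a chart, the datum $q$ is absorbed by adding $m(x)q(x)e_d$ to $F$, where $m\rd x={\rm d}\Sigma$. This field is divergence free and tangent to the wall. The proof of (i) now applies with $G=0$ and with the one-sector versions of Lemmas~\ref{L:A1} and~\ref{L:A2}.

\smallskip
(iii) For $A'$ close to $A$, move $\sigma(A'-A)\nabla W$ into $F$ and sum a Neumann series. This gives smooth dependence. For smooth coefficients and data, (i) and (ii) hold with an exponent slightly larger than $\alpha$, so $W\in h^{1+\alpha}_\pm$. The last claim follows by density.
\end{proof}

We now transform \eqref{M} to the fixed domains $D^\pm$. Choose $\chi\in{\rm C}_0^\infty((-4\delta,4\delta))$ with $\chi=1$ on $[-\delta,\delta]$ and $|\chi'|\leq1/(2\delta)$. For $f\in\cV_\alpha$, the map
\[
\Xi_f(x,s):=(x,s+\chi(s)f(x)),
\]
extended by the identity, is a diffeomorphism of $\ov\Omega$ taking $\Sigma$ to $\Gamma_f$. Up to a constant, $U(f):=u\circ\Xi_f$ solves \eqref{TP} with $F=0$, $g=\gamma(\cdot,f)$, and
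\[
A(f):=\det(D\Xi_f)\,D\Xi_f^{-1}D\Xi_f^{-\top}.
\]
The angles of $D^\pm$ in the metric $A(f)^{-1}$ are the contact angles of $\Gamma_f$, so Proposition~\ref{P:S} applies. Define
\[
J(f):=-\sigma A(f)\nabla U(f),\qquad\Phi(f):=J(f)\cdot\nu_\Sigma .
\]

\begin{lemma}\label{L:Phi}
The maps $U:\cV_\alpha\to h^{1+\alpha}_\pm$ and $\Phi:\cV_\alpha\to h^\alpha(\Sigma)$ are smooth, and $\int_\Sigma\Phi(f)=0$. The set $\cO_\alpha$ is open and consists of those $f\in\cV_\alpha$ for which
\begin{equation}\label{at}
\tilde a(f):=[\p_sU(f)]-\p_s\gamma(\cdot,f)>0\quad\text{on }\Sigma .
\end{equation}
For interfaces in $\cV_\alpha$, problem \eqref{M} is equivalent to
\begin{equation}\label{EE}
f'=\Phi(f),\qquad f(0)=f_0 .
\end{equation}
\end{lemma}

\begin{proof}
The entries of $A(f)$ and the jump $\gamma(\cdot,f)$ are smooth functions of $(x,s,f,\nabla f)$. Smoothness therefore follows from Proposition~\ref{P:S}. The field $J(f)$ is continuous and divergence free in each phase, is tangent to the wall, and has a continuous normal component across $\Sigma$. Hence $\Phi(f)$ is well defined and has mean zero.

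Since $[\nabla p]=a\nu$, we have $\tilde a=(\nu\cdot\p_s)a$, and $\nu\cdot\p_s>0$. This proves the statement on $\cO_\alpha$. Finally, $\Xi_f$ pulls back the flux $v\cdot\nu\rd\Gamma_f$ to $\Phi(f)\rd\Sigma$. By our choice of volume element, it pulls back $V\rd\Gamma_f$ to $\p_tf\rd\Sigma$.
\end{proof}

\section{The evolution equation for $f$}\label{S:3}

\subsection*{Parabolicity under the two conditions}
The core of Theorem~\ref{MT1} is the following generation result.

\begin{thm}\label{T:gen}
For $f\in\cO_\alpha$, the operator $\p\Phi(f)$ with domain $h^{1+\alpha}(\Sigma)$ generates a strongly continuous analytic semigroup on $h^\alpha(\Sigma)$.
\end{thm}

Two lemmas precede the proof. Fix $f\in\cO_\alpha$ and drop it from $A$, $U$, $J$, and $\tilde a$. For $g\in h^{1+\alpha}(\Sigma)$, let $W$ solve \eqref{TP} with $F=0$, and put $\cG g:=-\sigma A\nabla W\cdot\nu_\Sigma$. Green's formula gives
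\begin{equation}\label{Gpos}
\int_\Sigma\bar g\,\cG g=\int_\Omega\sigma A\nabla W\cdot\nabla\ov W .
\end{equation}

\begin{lemma}\label{L:G}
The operator $\cG:h^{1+\alpha}(\Sigma)\to h^\alpha(\Sigma)$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
By \eqref{Gpos}, the kernel consists of the constants. Every $\cG g$ has mean zero. Conversely, for mean-free $q\in h^\alpha(\Sigma)$, the function $W$ from Proposition~\ref{P:S}(ii) with $F=0$ satisfies $\cG[W]=q$.
\end{proof}

Consider the path
\[
L_\tau:=\tau\p\Phi(f)-(1-\tau)\cG,\qquad\tau\in[0,1].
\]
Differentiating \eqref{TP}, we find $L_\tau k=Q\cdot\nu_\Sigma$, where
\begin{equation}\label{lin}
Q:=-\sigma A\nabla W-\tau\sigma\,\p A(f)[k]\nabla U,\qquad[W]=\big(\tau\p_s\gamma(\cdot,f)-1+\tau\big)k,
\end{equation}
and $\int_\Omega Q\cdot\nabla\varphi=0$ for all $\varphi\in H^1(\Omega)$. Proposition~\ref{P:S} shows that, uniformly in $\tau$,
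\begin{equation}\label{Wb}
\|W\|_{1+\beta}\leq C_\beta\|k\|_{1+\beta},\qquad0<\beta\leq\alpha .
\end{equation}

In a chart and for $|s|\leq\delta$ we have
\[
A=(I-e_d\otimes\nabla f)\,A^0(x,s+f)\,(I-\nabla f\otimes e_d),
\]
where $A^0$ is smooth and functions on $\Sigma$ are extended constantly in $s$. Because $\nabla k\cdot e_d=0$, differentiation gives
\begin{equation}\label{Q}
Q=-\sigma A(\nabla W-\tau\,\p_sU\,\nabla k)-\tau(J\cdot\nabla k)e_d+\tau kb_0,\qquad L_\tau k=\frac{Q_d|_{s=0}}{m},
\end{equation}
with a fixed, piecewise ${\rm C}^\alpha$ vector field $b_0$.

\begin{lemma}\label{L:res}
There are $C,\omega>0$ such that
\[
|\zeta|\,\|k\|_\alpha+\|k\|_{1+\alpha}\leq C\|(\zeta-L_\tau)k\|_\alpha
\]
for all $\tau\in[0,1]$, $k\in h^{1+\alpha}(\Sigma)$, and $\zeta\in\C$ with $\re\zeta\geq0$ and $|\zeta|\geq\omega$.
\end{lemma}

\begin{proof}
By \eqref{Wb},
\begin{equation}\label{triv}
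|\zeta|\,\|k\|_\alpha\leq\|(\zeta-L_\tau)k\|_\alpha+C\|k\|_{1+\alpha},
\end{equation}
so only $\|k\|_{1+\alpha}$ has to be estimated. If the estimate fails, there are $\tau_j\to\tau$, $\zeta_j$, and $k_j$ with
\[
\re\zeta_j\geq0,\qquad|\zeta_j|\to\infty,\qquad\|k_j\|_{1+\alpha}=1,\qquad\|(\zeta_j-L_{\tau_j})k_j\|_\alpha\to0 .
\]
Let $W_j$ and $Q_j$ be given by \eqref{lin}. We pass to subsequences without comment.

\smallskip
\noindent{\bf Step 1: the scale.} From \eqref{triv} and interpolation,
\begin{equation}\label{small}
\|k_j\|_\alpha\leq C|\zeta_j|^{-1},\qquad\|\nabla k_j\|_\infty\leq C|\zeta_j|^{-\alpha}.
\end{equation}
Moreover $\|k_j\|_{1+\beta}\to0$ for $\beta<\alpha$. Hence \eqref{Wb} gives $\|\nabla W_j\|_\infty\to0$ and $\|W_j\|_{1+\alpha}\leq C$.

Since $\|k_j\|_{1+\alpha}=1$, there are $c>0$ and points $x_j\neq x_j'$ in a compact part of one chart with
\begin{equation}\label{osc}
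|\nabla k_j(x_j)-\nabla k_j(x_j')|\geq c\,r_j^\alpha,\qquad r_j:=|x_j-x_j'|.
\end{equation}
By \eqref{small}, $r_j|\zeta_j|\leq C$. We may assume that $x_j\to x_*$ and $r_j\zeta_j\to\zeta$, where $\re\zeta\geq0$.

If ${\rm dist}(x_j,\p\Sigma)/r_j\to\infty$, set $\bar x_j:=x_j$; this is the \emph{flat case}. Otherwise we may assume that the quotient is bounded, and we let $\bar x_j$ be the nearest point of $\p\Sigma$; this is the \emph{wedge case}.

\smallskip
\noindent{\bf Step 2: the limit.} Put $z_j:=(\bar x_j,0)$. Subtract from each of $k_j$, $W_j^+$, $W_j^-$ its first order Taylor polynomial at $z_j$, evaluate at $z_j+r_jz$, and divide by $r_j^{1+\alpha}$. The gradients of the resulting functions vanish at $0$ and have bounded $\alpha$-H\"older seminorms. So the functions converge locally in ${\rm C}^1$ to limits $k$ and $W^\pm$, with $|\nabla k|+|\nabla W^\pm|\leq C|z|^\alpha$. By \eqref{osc}, $k$ is not affine.

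Let a star denote one-sided values at $(x_*,0)$, and set
\[
w^\pm:=W^\pm-\tau(\p_sU^\pm)_*\,k .
\]
We have $\|\nabla W_j\|_\infty+\|\nabla k_j\|_\infty+\|k_j\|_\alpha\to0$. Therefore the oscillation of the coefficients and the lower order term in \eqref{Q} disappear in the limit, and
\[
r_j^{-\alpha}\big(Q_j^\pm(z_j+r_jz)-Q_j^\pm(z_j)\big)\to Q^\pm:=-\sigma^\pm A_*\nabla w^\pm-\tau(J^\pm_*\cdot\nabla k)e_d
\]
locally uniformly. The fields $Q^\pm$ are divergence free. In the wedge case they are tangent to the wall, because $z_j$ lies on it. The field $(J_*^\pm\cdot\nabla k)e_d$ has the same two properties, being independent of $s$. Thus $\dv(A_*\nabla w^\pm)=0$, with vanishing conormal derivative on the wall.

The coefficient in the jump condition of \eqref{lin} is of class ${\rm C}^{1+\alpha}$. Using \eqref{small} again, we obtain $[W]=(\tau(\p_s\gamma)_*-1+\tau)k$, that is,
\begin{equation}\label{jump}
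[w]=-a_\tau k,\qquad a_\tau:=\tau\tilde a_*+1-\tau .
\end{equation}
By \eqref{at}, $a_\tau>0$.

Finally, subtract from $(\zeta_j-L_{\tau_j})k_j$ its value at $\bar x_j$, rescale, and divide by $r_j^\alpha$. The limit is
\begin{equation}\label{dyn}
m_*(\zeta k+q)=Q_d^\pm\quad\text{on }\{s=0\},\qquad q(x):=\lim_{j\to\infty}\zeta_jr_j^{1-\alpha}\nabla k_j(\bar x_j)\cdot x .
\end{equation}
By \eqref{small}, $|\zeta_jr_j^{1-\alpha}\nabla k_j(\bar x_j)|\leq C|r_j\zeta_j|^{1-\alpha}$. So this limit exists along a subsequence, and $q=0$ if $\zeta=0$.

\smallskip
\noindent{\bf Step 3: the contradiction.} Eliminating $k$ from \eqref{jump} and \eqref{dyn} gives
\[
\sigma^\pm(A_*\nabla w^\pm)_d=a_\tau^{-1}\big(m_*\zeta+\tau J_*^\pm\cdot\nabla_x\big)[w]-m_*q .
\]
In the wedge case $J_*^\pm\cdot e_1=0$, since $J$ is tangent to the wall. Hence $J_*^\pm\cdot\nabla_x$ is a derivative along the edge. After a linear change of variables that turns $A_*$ into a multiple of the identity, Proposition~\ref{P:Liou} applies in both cases. It shows that $w^\pm$ are affine. By \eqref{jump}, $k$ is affine, a contradiction.
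\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gen}]
Let $\zeta$ be as in Lemma~\ref{L:res}. The embedding $h^{1+\alpha}(\Sigma)\hookrightarrow h^\alpha(\Sigma)$ is compact, so $\zeta-L_0$ has index zero by Lemma~\ref{L:G}. It is injective by Lemma~\ref{L:res}, hence invertible. The method of continuity shows that $\zeta-L_1$ is invertible too. Together with the estimate of Lemma~\ref{L:res} and the density of the domain, this proves the theorem.
\end{proof}

\subsection*{Proof of Theorem~\ref{MT1}}
\noindent{\bf Well-posedness.} By Lemma~\ref{L:Phi} and Theorem~\ref{T:gen}, (L1) applies to \eqref{EE}. For uniqueness we lower the exponent, as in \cite{MP26}. Let $0<\beta<\alpha$. By interpolation, any solution in the stated class is locally $(\alpha-\beta)$-H\"older continuous on $[0,T^+)$ with values in $h^{1+\beta}(\Sigma)$. Since $\cO_\alpha\subset\cO_\beta$, it agrees with the solution given by (L1) for the exponent $\beta$.

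\smallskip
\noindent{\bf Smoothing.} We use a localized form of Angenent's parameter trick \cite{An90}. Fix $T<T^+$, a point $x_0\in\Sigma$, and a cutoff $\psi$ supported in a chart and equal to $1$ near $x_0$. Let $\varrho$ and $\omega$ be small vectors in $\R^{d-1}$, with vanishing first component if $x_0\in\p\Sigma$. Then $\Theta_\varrho(x):=x+\psi(x)\varrho$ is a diffeomorphism of $\Sigma$. The map
\[
\Phi(f,\varrho):=\Phi(f\circ\Theta_\varrho^{-1})\circ\Theta_\varrho
\]
is smooth. Indeed, up to the Jacobian of $\Theta_\varrho$, it is the flux obtained in Section~\ref{S:2} when $\Xi_f$ is replaced by $(x,s)\mapsto(\Theta_{\chi(s)\varrho}(x),s+\chi(s)f(x))$.

The pair $f_\omega(t):=f(t)\circ\Theta_{t\omega}$, $\varrho(t):=t\omega$ solves
\[
f_\omega'=\Phi(f_\omega,\varrho)+\psi\,(D\Theta_\varrho^{-1}\omega)\cdot\nabla f_\omega,\qquad\varrho'=\omega,\qquad(f_\omega,\varrho)(0)=(f_0,0).
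\]
Generating an analytic semigroup with a given domain is an open property. So (L1), (L2), and the uniqueness argument above apply near the compact set $f([0,T])\times\{0\}$ when $\omega$ is small. It follows that $(t,\omega)\mapsto f_\omega(t)(x_0)=f(t,x_0+t\omega)$ is smooth for $0<t<T$ and small $\omega$. This proves (ii).

\smallskip
\noindent{\bf Stability.} Now $\gamma$ is constant on $\Sigma$, so $\nabla U(0)=0$ and $\Phi(0)=0$. The function $\tilde a=-\p_s\gamma$ is smooth and positive, and $\p\Phi(0)k=-\cG(\tilde ak)$. Since $\Phi$ has mean-free values, \eqref{EE} restricts to the mean-free subspaces, where Theorem~\ref{T:gen} remains valid.

The resolvent is compact, so the spectrum consists of isolated eigenvalues. For an eigenpair $(\zeta,k)$, \eqref{Gpos} gives
\[
\zeta\int_\Sigma\tilde a|k|^2=-\int_\Sigma\ov{\tilde ak}\,\cG(\tilde ak)\leq0 .
\]
Equality would make $\tilde ak$ constant, which is impossible for a mean-free $k\neq0$. The spectral bound is therefore negative, and (L3) gives (iii).\qed

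\section{On the necessity of the angle condition}\label{S:4}

When $\lambda<1$, we detect the singular part of a solution by pairing it with a dual singular function, in the manner of Maz'ya and Plamenevskii \cite{MP77}.

Let $\K$ be a wedge with $\lambda<1$, and let $\phi$ be the function from Lemma~\ref{L:A1}. Its Kelvin transform
\[
w_*(z):=|z|^{2-d-2\lambda}\phi(\xi),\qquad z=(\xi,y),
\]
is $\sigma$-harmonic away from the origin. By homogeneity, the function $|\nabla w_*|+|w_*|/|z|$ has, on $B_{2R}\setminus B_R$,
\begin{equation}\label{hom}
L_1\text{-norm }CR^{1-\lambda}\qquad\text{and}\qquad L_2\text{-norm }CR^{1-\lambda-d/2}.
\end{equation}

Fix a smooth cutoff $\vartheta$, equal to $1$ near $0$ and supported in $\{|z|<1/4\}$, and define
\[
\cC(W):=\int_\K\sigma(w_*\nabla W-W\nabla w_*)\cdot\nabla\vartheta .
\]
The integral $\int\sigma\nabla w_*\cdot\nabla(\vartheta(\cdot/R))$ does not depend on $R$, by the equation for $w_*$. It is also proportional to $R^{-\lambda}$, so it is zero. In other words, $w_*$ has no net flux, and $\cC$ vanishes on constants.

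\begin{lemma}\label{L:C}
Let $A$ be symmetric, uniformly elliptic, and Lipschitz on $B_1$, with $A(0)=I$. Let $W$ be Lipschitz on $B_1$ with $\int\sigma A\nabla W\cdot\nabla\varphi=0$ for all $\varphi\in H^1(B_1)$ vanishing on $\{|z|=1\}$. Then
\[
|\cC(W)|\leq C\Lip(A)\,\|\nabla W\|_{L_2(B_1)},
\]
where $C$ depends only on $\K$, $\sigma$, $\vartheta$, and the ellipticity bounds.
\end{lemma}

\begin{proof}
We may assume $W(0)=0$. Test the equation for $W$ with $\vartheta w_*$, and the equation for $w_*$ with $\vartheta W$. Both tests are justified by cutting off at $|z|\sim\e$: since $W$ is Lipschitz, \eqref{hom} bounds the errors by $O(\e^{1-\lambda})$. Subtracting the two identities gives
\[
\cC(W)=-\int_{B_1}\sigma(A-I)\nabla W\cdot\nabla(\vartheta w_*).
\]
After even reflection at the wall, local boundedness \cite[Theorem 8.17]{GT01} and the inequalities of Caccioppoli and Poincar\'e give
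\[
\|\nabla W\|_{L_2(B_R)}\leq CR^{d/2-1}\|\nabla W\|_{L_2(B_1)},\qquad R\leq1/4.
\]
By \eqref{hom}, the shell $|z|\sim R$ contributes at most $C\Lip(A)R^{1-\lambda}\|\nabla W\|_{L_2(B_1)}$. Summation over dyadic $R$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
Suppose that the fixed-time solution is classical for every smooth $f$ in an open neighborhood $\mathcal N$ of $f_0$.

\smallskip
\noindent{\bf Step 1: reduction to $\lambda<1$.} At the given contact point, $\nabla\gamma\cdot n\neq0$. Changing only $\p_{x_1}f$ there rotates $\nu$ in the plane spanned by $\nu$ and $n$, and $\nabla\gamma$ has a nonzero component in this plane. If $[\mu]=0$, we can thus find a smooth $f\in\mathcal N$ with $\nabla\gamma\cdot(n-(\nu\cdot n)\nu)\neq0$ at a contact point. This contradicts \eqref{CL}.

Let $[\mu]\neq0$. In the same way we find a smooth $f\in\mathcal N$ and a point $z_0\in\p\Gamma_f$ at which $[\mu]\,\nu\cdot n<0$ and $\nabla\gamma\cdot n\neq0$. From now on, $\nu$, $a$, $v^\pm$, $\nabla u^\pm$, and $\nabla\gamma$ denote values at $z_0$. We have $\lambda<1$, and $a\neq0$ by \eqref{CL}. The vector $[v]$ is orthogonal to $\nu$ and $n$, hence parallel to the contact line.

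Choose a smooth chart centered at $z_0$, with orthogonal derivative there, in which the phases are $\K^\pm$. The coefficient matrix $A$ of the Laplacian in this chart is smooth, and $A(0)=I$.

\smallskip
\noindent{\bf Step 2: a perturbation at scale $r$.} Let $k\in{\rm C}_0^\infty(\K\setminus\ov{B_1})$ be real. For small $r$ and $\e$, deform $\Gamma_f$ by the diffeomorphism
\[
z\mapsto z+\e\,r\,k(z/r)\,\nu .
\]
For fixed $r$ and small $\e$, the new interface is smooth and belongs to $\mathcal N$. Let $U_\e$ be the pullback of its potential. It solves a problem of the form \eqref{TP}, with a matrix $A_\e$ and a jump that are smooth in $\e$ and independent of $\e$ on $B_r$.

By the Lax--Milgram lemma, the derivative $\dot U:=\p_\e U_\e|_{\e=0}$ exists in $H^1$ of each phase. Moreover $\|\nabla\dot U\|_{L_2}\leq Cr^{d/2}$. Indeed, both $\p_\e A_\e\nabla U_0$ and the gradient of the natural extension of $[\dot U]$ are bounded and supported in $B_{Cr}$.

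By assumption, $(U_\e-U_0)/\e$ is a Lipschitz solution of the homogeneous problem in $B_r$. Apply Lemma~\ref{L:C} to its rescaling and let $\e\to0$. For $W_r(z):=r^{-1}\dot U(rz)$ this gives
\begin{equation}\label{Cr}
\|\nabla W_r\|_{L_2}\leq C,\qquad|\cC(W_r)|\leq Cr .
\end{equation}

\smallskip
\noindent{\bf Step 3: the limit $r\to0$.} After subtracting constants, a subsequence of $W_r$ converges weakly in $H^1$ on bounded parts of $\K^\pm$. The limit $W$ satisfies $\nabla W\in L_2(\K)$, $[W]=(\p_\nu\gamma)k$, and $\cC(W)=0$. We have
\[
\p_\e A_\e|_{\e=0}(rz)\to(\p_\nu k)I-\nu\otimes\nabla k-\nabla k\otimes\nu
\]
uniformly, and $\nabla U_0^\pm$ is continuous at $0$. With $w:=W-(\p_\nu u)k$, it follows that the field
\[
-\sigma\nabla w+(\p_\nu k)v-(v\cdot\nabla k)\nu
\]
is weakly divergence free in $\K$ and tangent to the wall. In each phase, the sum of its last two terms is divergence free and vanishes near the wall. Hence $w^\pm$ are harmonic, satisfy the Neumann condition on the wall, and
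\[
[w]=-ak,\qquad[\sigma\p_\nu w]=-[v]\cdot\nabla k\qquad\text{on }S .
\]

Green's formula now gives
\begin{align*}
\int_\K\sigma\nabla w\cdot\nabla\big((1-\vartheta)w_*\big)&=-\int_Sk\,[v]\cdot\nabla w_*,\\
\int_\K\sigma\nabla w_*\cdot\nabla\big((1-\vartheta)w\big)&=\int_Sak\,\sigma\p_\nu w_* .
\end{align*}
Here a cutoff at $|z|\sim R$ produces errors that vanish as $R\to\infty$, by \eqref{hom}. For the second identity one first subtracts from $w$ its mean over the shell, using that $w_*$ has no net flux, and then applies Poincar\'e's inequality. Since $w=W$ on $B_1$, subtraction yields
\[
0=\cC(W)=\int_Sk\,\big(a\,\sigma\p_\nu w_*+[v]\cdot\nabla w_*\big).
\]

At interior points of $S$ with $y=0$ we have $[v]\cdot\nabla w_*=0$, whereas $\sigma\p_\nu w_*\neq0$ by Lemma~\ref{L:A1}. As $a\neq0$, a nonnegative bump $k$ concentrated near such a point outside $\ov{B_1}$ gives a contradiction.
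\end{proof}

\section{On the instability of the Dietz tongue}\label{S:5}

Let $\Omega=\R\times(0,1)$. A divergence free field $v\in L_2(\Omega)$ that is tangent to the walls has the form $v=(\p_y\psi,-\p_x\psi)$ with $\psi\in H^1_0(\Omega)$. Let $\mu_t$ equal $\mu^\pm$ on $\Omega^\pm(t)$. Multiplying Darcy's law by $(\p_y\varphi,-\p_x\varphi)$ and using $[u]=\gamma$, we see that the stream function $\psi_t\in H_0^1(\Omega)$ at time $t$ is determined by
\begin{equation}\label{psi}
\mathcal B_t(\psi_t,\varphi):=\int_\Omega\mu_t\nabla\psi_t\cdot\nabla\varphi=\int_0^1\beta_t(y)\,\varphi(f(t,y),y)\rd y
\end{equation}
for all $\varphi\in H_0^1(\Omega)$, where $\beta_t:=-\gamma_1\p_yf(t,\cdot)-\gamma_2$. The kinematic condition becomes
\begin{equation}\label{kin}
\p_tf=\p_yq,\qquad q(t,y):=\psi_t(f(t,y),y).
\end{equation}
A \emph{weak solution} is a function $f\in{\rm C}([0,T]\times[0,1])$, uniformly Lipschitz in $y$, that satisfies \eqref{kin} in the sense of distributions on $(0,T)\times(0,1)$.

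Assume that $f$ is a weak solution as in Theorem~\ref{MT3}, satisfying \eqref{slope}. The map $(x,y)\mapsto(-x,1-y)$ preserves the hypotheses and exchanges the phases, so we may suppose that $\mu^+<\mu^-$. We also suppose that $\beta_0\geq0$. In the other case the estimates below hold for $-\psi_t$. At each time we translate $\psi_t$ so that the lower contact point is the origin. Let $H_r:=\{|z|<r,\ y>0\}$, and let $C_r$ be the circular part of its boundary.

The proof rests on the observation that $y$ is a strict subsolution. For compactly supported $0\leq\varphi\in H^1_0(\Omega)$,
\[
\mathcal B_t(y,\varphi)=[\mu]\int_{\Gamma(t)}\p_yf\,\varphi\rd y\leq-2c\int_{\Gamma(t)}\varphi\rd y,\qquad c:=\frac{\mu^--\mu^+}{2M}.
\]
Put $K_0:=c^{-1}\sup_t\|\beta_t\|_\infty>0$. Call a pair $(t,K)$ \emph{admissible} if $K\geq K_0$, or if $t=0$ and $K>0$. For admissible pairs,
\begin{equation}\label{super}
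\mathcal B_t(\psi_t-Ky,\varphi)\geq cK\int_{\Gamma(t)}\varphi\rd y .
\end{equation}

\begin{lemma}\label{L:grow}
There is $\kappa=\kappa(M,\mu^\pm)>0$ with the following property. If $(t,K)$ is admissible, $r\leq1/2$, and $\psi_t\geq Ky$ on $C_r$, then
\[
\psi_t\geq Ky\quad\text{in }H_r,\qquad\psi_t\geq(1+\kappa)Ky\quad\text{on }C_{r/2}.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{super} and the maximum principle. The function $w(z):=(Kr)^{-1}(\psi_t-Ky)(rz)$ is thus nonnegative in $H_1$. It satisfies \eqref{super} with $K=1$ for the rescaled interface, which lies in $\{|x|\leq My\}$.

Set $y_0:=1/(8M)$ and $E:=\{|z|\leq3/4,\ y\geq y_0\}$. The Green function in $H_1$ of a uniformly elliptic operator in divergence form has a positive lower bound on $E\times E$, depending only on $E$ and the ellipticity bounds \cite{LSW63}. The part of the interface with $y_0\leq y\leq2y_0$ lies in $E$. Comparison with its Green potential gives $w\geq\kappa_1>0$ on $E$.

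The interface does not meet the rectangles $\{1/4<|x|<5/8,\ 0<y<y_0\}$. There $w$ is harmonic and nonnegative, and $w\geq\kappa_1$ on the top sides. Hence $w\geq\kappa_2y$ for $3/8\leq|x|\leq1/2$ and $0<y<y_0$. These sets and $E$ cover $C_{1/2}$, so $w\geq\kappa y$ on $C_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT3}]
For $\varphi\in{\rm C}_0^\infty(\Omega)$, the right side of \eqref{psi} equals
\[
\int_{\Omega^+(t)}(\gamma_2\p_x\varphi-\gamma_1\p_y\varphi).
\]
Since $f$ is continuous, this functional is continuous in $t$ with values in $H^{-1}(\Omega)$, and $\mu_t$ is continuous in $t$ in measure. So $t\mapsto\psi_t$ is continuous in $H_0^1(\Omega)$. The source is the divergence of a bounded field, so the $\psi_t$ are locally H\"older continuous on $\ov\Omega$, uniformly in $t$ \cite[Theorem 8.29]{GT01}. Thus $\psi_t(z)$ is jointly continuous in $(t,z)$. Near any point of the lower wall other than the origin, $\psi_t$ is harmonic and vanishes on the wall. By odd reflection, $\nabla\psi_t$ is jointly continuous there.

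Because $\beta_0\geq0$ and $\beta_0\not\equiv0$, the strong maximum principle gives $\psi_0>0$ in $\Omega$. By Hopf's lemma at the endpoints of $C_{1/2}$, we have $\psi_0\geq Ky$ on $C_{1/2}$ for some $K>0$. Repeated use of Lemma~\ref{L:grow} at $t=0$ produces $r_0>0$ with $\psi_0\geq2K_0y$ on $C_{r_0}$. By the continuity just proved, there is $t_0\in(0,T]$ such that $\psi_t\geq K_0y$ on $C_{r_0}$ for all $t\leq t_0$. Lemma~\ref{L:grow} now applies at all these times and yields
\[
\psi_t\geq(1+\kappa)^jK_0\,y\quad\text{in }H_{2^{-j}r_0},\qquad j\geq0,\quad0\leq t\leq t_0 .
\]

The point of $\Gamma(t)$ at height $r$ is within distance $(M+1)r$ of the contact point. Hence $q(t,r)/r\to\infty$ as $r\to0$, uniformly for $t\leq t_0$. On the other hand, $q$ is continuous and $q(t,0)=0$. Integrating \eqref{kin} therefore gives
\[
\frac1r\int_0^r\big(f(t_0,y)-f_0(y)\big)\rd y=\int_0^{t_0}\frac{q(t,r)}{r}\rd t .
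\]
As $r\to0$, the left side stays bounded and the right side does not. This contradiction proves the theorem.
\end{proof}

\appendix
\section{Transmission problems in a wedge}\label{S:A}

Let $K$ be an open half-plane, divided by a ray $\ell$ from $0\in\p K$ into sectors $K^\pm$ with angles $\theta^\pm\in(0,\pi)$. Set
\[
\K:=K\times\R^{d-2},\qquad\K^\pm:=K^\pm\times\R^{d-2},\qquad S:=\ell\times\R^{d-2}.
\]
Points are written $z=(\xi,y)$, and $B_R:=\{z\in\K:|z|<R\}$. We call $\p\K$ the wall. The normal $\nu$ of $S$ points into $\K^+$, and $\lambda$ is given by \eqref{lam}. A function $w\in H^1(B_R)$ is \emph{$\sigma$-harmonic} if $\int\sigma\nabla w\cdot\nabla\varphi=0$ for all $\varphi\in H^1(B_R)$ vanishing on $\{|z|=R\}$.

The first two lemmas have \emph{one-sector versions}. In these, $\K$ is replaced by $\K^+$ or $\K^-$, and the transmission conditions on $S$ are replaced by a Neumann condition.

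\begin{lemma}\label{L:A1}
\begin{itemize}
\item[(i)] No nonzero $\sigma$-harmonic function of $\xi$ alone is homogeneous of a degree in $(0,\lambda)$. There is such a function $\phi$ of degree $\lambda$, and $\sigma\p_\nu\phi\neq0$ on $\ell$.
\item[(ii)] Let $\lambda>1$. Given an affine function $g$ on $S$ and constants $c_0$, $c^\pm$, there is a piecewise affine $P$ with
\[
[P]=g,\quad[\sigma\p_\nu P]=c_0\quad\text{on }S,\qquad\p_nP^\pm=c^\pm\quad\text{on the wall},
\]
and $|\nabla P|\leq C(|\nabla g|+|c_0|+|c^+|+|c^-|)$.
\end{itemize}
In one sector, the first statement of {\rm(i)} also holds, and any constant Neumann data on the two faces are attained by a linear function.
\end{lemma}

\begin{proof}
(i) A solution of degree $\kappa>0$ equals $C^\pm|\xi|^\kappa\cos(\kappa\omega^\pm)$ in $K^\pm$, where $\omega^\pm\in(0,\theta^\pm)$ is the angle from the wall. For $\kappa<\pi/\max\theta^\pm$ we have $\sin(\kappa\theta^\pm)>0$. Continuity of the flux then means $C^\pm=\pm C\mu^\pm/\sin(\kappa\theta^\pm)$, and the flux is nonzero if $C\neq0$. Continuity of the function is the equation in \eqref{lam} with $\kappa$ in place of $\lambda$.

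(ii) Take $\nabla_yP^-=0$ and $\nabla_yP^+=\nabla_yg$. What remains is a system of four linear equations for the four components of $\nabla_\xi P^\pm$. By (i), the homogeneous system has only the zero solution.

In one sector, the degrees are the multiples of $\pi/\theta^\pm>\lambda$, and the normals of the two faces are linearly independent.
\end{proof}

\begin{lemma}\label{L:A2}
Let $\lambda>1$ and let $w$ be $\sigma$-harmonic in $B_R$. There is a linear function $l$ of $y$ such that
\[
\int_{B_r}\sigma|\nabla(w-l)|^2\leq\Big(\frac rR\Big)^{d+2(\lambda-1)}\int_{B_R}\sigma|\nabla w|^2,\qquad0<r\leq R.
\]
The same holds in one sector.
\end{lemma}

\begin{proof}
Expand $w$ in eigenfunctions of the $\sigma$-weighted Neumann problem on the half-sphere. Since $w$ has finite energy, this writes $w$ as a sum of homogeneous $\sigma$-harmonic functions of nonnegative degrees. They are orthogonal for the weighted Dirichlet form on every $B_r$. It therefore suffices to show that a homogeneous solution $w$ of degree $\kappa\in(0,\lambda)$ is a linear function of $y$.

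By difference quotients and Caccioppoli's inequality, all $y$-derivatives of $w$ are $\sigma$-harmonic. The second ones have the negative degree $\kappa-2$, so they vanish. Thus $w=w_0(\xi)+y\cdot w_1(\xi)$, where $w_0$ and the components of $w_1$ are $\sigma$-harmonic of degrees $\kappa$ and $\kappa-1$. By Lemma~\ref{L:A1}, $w_0=0$ and $w_1$ is constant.
\end{proof}

The Liouville theorem below also covers the \emph{flat case}. There $K=\R$, $K^\pm=\pm(0,\infty)$, $\ell=\{0\}$, and $y\in\R^{d-1}$, and there is no wall.

\begin{prop}\label{P:Liou}
Let $\alpha\in(0,1)$, and in the wedge case let $\lambda>1+\alpha$. Let $\re\zeta\geq0$, let $b^\pm$ be real vectors, and let $q$ be affine on $S$, with $q=0$ if $\zeta=0$. Suppose that $w^\pm\in{\rm C}^1(\ov{\K^\pm})$ are harmonic, that $\p_nw^\pm=0$ on the wall, that $|\nabla w^\pm|\leq C(1+|z|)^\alpha$, and that
\begin{equation}\label{model}
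\sigma^\pm\p_\nu w^\pm=(\zeta+b^\pm\cdot\nabla_y)[w]+q\qquad\text{on }S .
\end{equation}
Then $w^+$ and $w^-$ are affine.
\end{prop}

\begin{proof}
\noindent{\bf Step 1: reduction to $q=0$.} Let $\zeta\neq0$. There is a piecewise affine $P$ that satisfies the wall condition and
\[
[P]=q/\zeta,\qquad[\sigma\p_\nu P]=[b]\cdot\nabla_y[P].
\]
This is clear in the flat case and follows from Lemma~\ref{L:A1}(ii) in the wedge case. Then $w+P$ solves \eqref{model} with a constant $q$, which we remove by adding a constant on the plus side.

\smallskip
\noindent{\bf Step 2: dependence on $y$.} Let $\cH:=H^1(K^+)\times H^1(K^-)$. For $\eta\neq0$, put $\zeta^\pm:=\zeta+ib^\pm\cdot\eta$ and define $T(\eta):\cH\to\cH'$ by
\[
\langle T(\eta)\psi,\varphi\rangle:=\int_K\sigma\big(\nabla\psi\cdot\nabla\varphi+|\eta|^2\psi\varphi\big)+\int_\ell[\psi]\,(\zeta^+\varphi^+-\zeta^-\varphi^-).
\]
We claim that $T(\eta)$ is an isomorphism.

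The first integral alone defines an isomorphism $T_0$, acting on each side separately. For $g\in L_2(\ell)$, let $E^\pm g\in H^1(K^\pm)$ be the preimage under $T_0$ of $\varphi\mapsto\int_\ell g\varphi^\pm$, and let $N^\pm g$ be its trace on $\ell$. The operators $N^\pm$ are bounded, self-adjoint, and nonnegative on $L_2(\ell)$. The equation $T(\eta)\psi=F$ is equivalent to
\[
\psi^\pm=(T_0^{-1}F)^\pm\mp\zeta^\pm E^\pm g,\qquad(1+\zeta^+N^++\zeta^-N^-)g=[T_0^{-1}F],
\]
with $g=[\psi]$. Since $\re\zeta^\pm\geq0$, the operator in parentheses has real part at least $1$. It is therefore invertible, and the claim follows.

Let $\cH_\e:=e^{\e(1+|\xi|^2)^{1/2}}\cH$. Conjugation by this weight changes $T(\eta)$ by $O(\e)$. So, given $\eta_0\neq0$, there is $\e>0$ such that $T(\eta):\cH_\e\to(\cH_{-\e})'$ is invertible near $\eta_0$, with an inverse that is smooth in $\eta$.

The map $y\mapsto w(\cdot,y)$ is continuous and polynomially bounded with values in $\cH_\e$. By Green's formula and \eqref{model}, its Fourier transform satisfies $T(\eta)\widehat w=0$. Hence $\widehat w$ vanishes near $\eta_0$. As $\eta_0\neq0$ was arbitrary, $w$ is a polynomial in $y$. The growth bound with $\alpha<1$ leaves only
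\[
w^\pm=w_0^\pm(\xi)+c^\pm\cdot y
\]
with constant vectors $c^\pm$, and \eqref{model} forces $\zeta[c]=0$. In the flat case, $w_0^\pm$ are harmonic functions of one variable, and we are done.

\smallskip
\noindent{\bf Step 3: the wedge with $\zeta=0$.} Each $w_0^\pm$ has constant Neumann data on both sides of $K^\pm$. After subtracting a linear function, these data vanish. The remainder expands in the functions $|\xi|^{j\pi/\theta^\pm}\cos(j\pi\omega^\pm/\theta^\pm)$, $j\geq0$. Since $\pi/\theta^\pm>\lambda>1+\alpha$, it is constant.

\smallskip
\noindent{\bf Step 4: the wedge with $\zeta\neq0$.} Now $\sigma^\pm\p_\nu w_0^\pm=\zeta[w_0]$ on $\ell$. Set
\[
E(R):=\int_{K\cap\{|\xi|<R\}}\sigma|\nabla w_0|^2,\qquad Z(R):=\int_{\ell\cap\{|\xi|<R\}}|[w_0]|^2 .
\]
By the growth bound and the condition on $\ell$, both are $O(R^{2+2\alpha})$ for large $R$.

The total flux through the arc $C_R:=K\cap\{|\xi|=R\}$ is zero. Green's formula thus gives, for every constant $c_1$,
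\[
E+\zeta Z=\int_{C_R}\sigma\,\p_rw_0\,\ov{(w_0-c_1)} .
\]
By Lemma~\ref{L:A1}(i), the first positive eigenvalue of the weighted Neumann problem on $C_1$ is $\lambda^2$. Apply the resulting Poincar\'e inequality to $w_0$ with its jump subtracted on the plus side. With $\|\cdot\|$ the norm of $L_2(C_R,\sigma)$, we get
\[
\min_{c_1}\|w_0-c_1\|\leq\frac R\lambda\|\p_{\rm tan}w_0\|+C(RZ')^{1/2}.
\]
Since $E'=\|\p_rw_0\|^2+\|\p_{\rm tan}w_0\|^2$, it follows that, for every $\e>0$,
\[
|E+\zeta Z|\leq(1+\e)\frac R{2\lambda}E'+C_\e Z' .
\]

Because $\re\zeta\geq0$, we also have $\max\{E,|\zeta|Z\}\leq|E+\zeta Z|$. So $Y:=E+\e|\zeta|Z$ satisfies
\[
Y\leq(1+\e)^2\frac R{2\lambda}Y'\qquad\text{for all large }R .
\]
Unless $Y\equiv0$, this makes $Y$ grow at least like $R^{2\lambda/(1+\e)^2}$. For small $\e$, that contradicts $Y=O(R^{2+2\alpha})$. Hence $E\equiv0$, and $w_0$ is constant.
\end{proof}

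\end{document}
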